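# The complete arithmetic Siegel–Weil formula for compact unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kudla's arithmetic Siegel–Weil formula, for all Fourier coefficients, on compact Shimura varieties of type $\mathrm U(n-1,1)$ for every $n\ge3$. The integral models are those of Li–Zhang and He–Li–Shi–Yang, with Krämer models at ramified places. We also obtain the arithmetic intersection number of any $n$ special divisors and the heights of special cycles of every codimension. The singular coefficients are deduced from the nonsingular ones by an uncertainty principle at an auxiliary inert place.

## 1. Introduction

### 1.1. Previous results

The arithmetic Siegel–Weil formula [Ku, Problem 6] predicts that the generating series of arithmetic degrees of special cycles is the central derivative of an Eisenstein series. Each nonsingular coefficient is concentrated at one place. The singular coefficients are global: they encode heights of cycles of every dimension, up to the arithmetic volume of the Shimura variety.

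* **Nonsingular coefficients** are known in all dimensions. The archimedean terms are due to Liu [Li] and Garcia–Sankaran [GS], and the inert terms to Li–Zhang [LZ]. For Krämer models, He–Shi–Yang [HSY] found the necessary modification of the Eisenstein series and proved the case $n=3$. He–Li–Shi–Yang [HLSY] proved the general case.
* **Singular coefficients** are partly known. Garcia–Sankaran computed their nonholomorphic parts. Chen [Ch] proved the corank one case on exotic smooth models over imaginary quadratic fields. Arithmetic volumes and the related rank one terms are treated by Bruinier–Howard [BH] and Guo [Gu].
* **The whole formula** is known for Shimura curves [KRY], for modular curves, and, by work of Chen–Zhu [CZ], for the product of two modular curves. To my knowledge, the last is the only known case with generic fibre of dimension greater than one.

We prove the whole formula in every dimension $n-1\ge2$. In particular, in the compact case the modification of [HSY] is also correct for singular coefficients, a question raised in [Ch, I, §1.3].

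### 1.2. Setting

Let $F/F_0$ be a CM extension and $d=[F_0:\mathbb Q]$. Let $V$ be a hermitian space of dimension $n$, of signature $(n-1,1)$ at one real place and $(n,0)$ at the others. Let $\Lambda\subset V$ be an $O_F$-lattice that is self-dual at every finite place, except that it may be almost self-dual at some inert places. Let $\Sigma$ consist of these places and the places ramified in $F$. Fix a CM type, and let $E\supset F$ be the reflex field of the associated Shimura variety of [RSZ]. We assume:

> **(H)** $F_0\ne\mathbb Q$ and $n\ge3$. Every place of $F_0$ that divides $2$ or is ramified over $\mathbb Q$ splits in $F$. The extension $E/F$ is unramified above $\Sigma$.

For example, take any $F_0\neq\mathbb Q$, and let $F$ be its compositum with an imaginary quadratic field in which all primes dividing $2\operatorname{disc}F_0$ split. For the induced CM type $E=F$, and every $V$ as above with $n\ge3$ is allowed.

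Let $\mathcal M$ be the integral model of [LZ, §14.1] and [HLSY]. It is a regular Deligne–Mumford stack of dimension $n$, proper and flat over $O_E$. It parametrizes polarized abelian schemes $A_0,A$ with $O_F$-action, together with a Krämer filtration at ramified places. The module $\operatorname{Hom}(A_0,A)$ of $O_F$-linear maps has a totally positive definite hermitian form. We write $T(x)$ for the Gram matrix of a tuple $x$, so that $T(xb)=b^*T(x)b$.

Let $\sigma:E\to\mathbb C$ lie over the real place $u$ of $F_0$. Let $V^u$ be the space that agrees with $V$ at finite places, has signature $(n-1,1)$ at $u$, and is positive definite elsewhere. It is anisotropic. Up to constant automorphism groups, $\mathcal M_\sigma(\mathbb C)$ is a union of copies of the Shimura variety of $\mathrm U(V^u)$. Each component is a quotient of the ball $\mathbb D$ of negative lines $z$ and comes with a lattice $\Lambda'\subset V^u$.

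The dual tautological bundle $\mathcal L$ has fibre $V^u_u/z^\perp$. Its integral structure is given in Lemma 2.1. A vector $x$ defines a section $s_x$ with divisor $\mathbb D(x)$. Put $R(x)=-(x_z,x_z)$, where $x_z$ is the projection to $z$, and metrize $\mathcal L$ by
$$\|s_x\|^2=4\pi e^{\gamma}R(x),$$
where $\gamma$ is Euler's constant. Kudla's Green function and the Kudla–Millson form are
$$\xi(x)=\int_1^\infty e^{-4\pi\lambda R(x)}\frac{d\lambda}\lambda,\qquad \omega(x)=dd^c\xi(x)+\delta_{\mathbb D(x)} .$$
The function $\xi(x)+\log\|s_x\|^2$ is smooth in $(x,z)$ and vanishes where $s_x=0$. So $\omega$ extends smoothly to $x=0$, with $\omega(0)=c_1(\widehat{\mathcal L})$.

For linearly independent $x=(x_1,\dots,x_r)$, the Green form of Garcia–Sankaran is
$$\xi(x)=\int_1^\infty\sum_j e^{-4\pi\lambda R(x_j)}\prod_{i\ne j}\omega(\sqrt\lambda\,x_i)\,\frac{d\lambda}\lambda .\tag{1.1}$$
It is invariant under $x\mapsto xk$ for $k\in \mathrm U(r)$. It agrees with $\xi(x_1)*\dots*\xi(x_r)$ modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$ [GS, §2 and Theorem 2.16].

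### 1.3. Arithmetic degrees

Let $\mathcal Z(T)\to\mathcal M$ parametrize the $x\in\operatorname{Hom}(A_0,A)^r$ with $T(x)=T$. Throughout, $y$ is a totally positive hermitian matrix over $F_\infty=F\otimes\mathbb R$.

Suppose $T$ is nonsingular, with diagonal entries $t_i$. Then $\mathcal Z(T)$ is open and closed in the fibre product of the divisors $\mathcal Z(t_i)$. Let $[\mathcal Z(T)]$ be the corresponding part of their intersection product, and put
$$\widehat{\mathcal Z}(T,y)=([\mathcal Z(T)],g(T,y)),\qquad g(T,y)=\sum_{x\in\Lambda'^r,\ T(x)=T}\xi(xa),\quad y_u=aa^* .$$
For $r=1$ we also put $\widehat{\mathcal Z}(0,y)=\widehat{\mathcal L}-(0,\log y_u)$.

Now let $T\in\operatorname{Herm}_n(F)$ have any rank $r$. Choose $b\in\mathrm{GL}_n(F)$, with columns $b_i$, such that $O_F^n=\bigoplus\mathfrak a_ib_i$ for fractional ideals $\mathfrak a_i$ and $b_{r+1},\dots,b_n$ span $\ker T$. Then $b^*Tb=T'\oplus0$, and $\mathcal Z(T)$ parametrizes $r$-tuples $x'$ with $x_i'\in\mathfrak a_i^{-1}\operatorname{Hom}(A_0,A)$ and $T(x')=T'$. Define $\widehat{\mathcal Z}_{\mathfrak a}(T',y')$ as above using such tuples; for $r=0$ it is $1$.

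Let $y'$ be the upper left $r\times r$ block of $y^\flat=b^{-1}y(b^*)^{-1}$, and set
$$\widehat{\deg}(T,y)=\widehat{\deg}\big(\widehat{\mathcal Z}_{\mathfrak a}(T',y')\,\widehat{\mathcal L}^{\,n-r}\big)-[E:F]\deg\big(\mathcal Z(T)_E\cdot\mathcal L^{n-r-1}\big)\log\frac{N_{F_0/\mathbb Q}(\det y^\flat/\det y')}{N(\mathfrak a_{r+1}\cdots\mathfrak a_n)} .\tag{1.2}$$
The second term is omitted when $r=n$.

This is the usual prescription of supplying the missing codimension by tautological classes. For $T=T'\oplus0$ and $y=y'\oplus\operatorname{diag}(y_i)$, it is the degree of $\widehat{\mathcal Z}(T',y')\prod_{i>r}\widehat{\mathcal Z}(0,y_i)$. Rescaling the $b_i$ visibly does not change (1.2). Our proof applies to every choice of $b$, so it also shows independence of that choice.

### 1.4. Results

Let $G=\mathrm U(n,n)$, with Siegel parabolic $P=MN$ and degenerate principal series $I(s)$. Let $\Phi^0(s)$ be the standard section attached to the incoherent data consisting of $1_{\widehat\Lambda^n}$ and the Gaussians at all real places. The modified central derivative of [HSY] and [HLSY, §1.3] is
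$$\partial\mathrm{Eis}(\tau)=\frac d{ds}\Big|_{s=0}\mathrm{Eis}(\tau,s,\Phi(s))=\sum_Te_T(y)q^T,\qquad \Phi(s)=\Phi^0(s)+s\sum_{v\in\Sigma}\Phi^v(s).$$
Here $y=\operatorname{Im}\tau$ and $q^T=e^{2\pi i\operatorname{Tr}\operatorname{tr}(T\tau)}$. The standard section $\Phi^v$ is obtained by replacing $1_{\Lambda_v^n}$ with an explicit linear combination of functions $1_{\Lambda''^n}$, where $\Lambda''$ runs over lattices in the other hermitian space at $v$. We will not need its coefficients.

Our starting point is the nonsingular formula.

> **(NS)** [HLSY, Theorem 1.4]. There is a constant $c\neq0$ such that $\widehat{\deg}\,\widehat{\mathcal Z}(T,y)=c\,e_T(y)$ for every nonsingular $T\in\operatorname{Herm}_n(F)$.

Recall that $\mathrm{Diff}(T)$, the set of places where the incoherent space does not represent $T$, is nonempty. Both sides vanish if it has more than one element. If $\mathrm{Diff}(T)=\{v\}$, the geometric side is supported above $v$.

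**Theorem A.** *Assume (H). For every $T\in\operatorname{Herm}_n(F)$, of any rank, $\widehat{\deg}(T,y)=c\,e_T(y)$. Moreover $c=-\frac12[E:F]\deg(\mathcal L_E^{n-1})$. Thus*
$$\sum_{T}\widehat{\deg}(T,y)\,q^T=-\tfrac12[E:F]\deg(\mathcal L_E^{n-1})\cdot\partial\mathrm{Eis}(\tau).$$

**Theorem B.** *Assume (H). For arbitrary $t_1,\dots,t_n\in F_0$, including zeros and improperly intersecting divisors,*
$$\widehat{\deg}\big(\widehat{\mathcal Z}(t_1,y_1)\cdots\widehat{\mathcal Z}(t_n,y_n)\big)=c\sum_{T:\ T_{ii}=t_i}e_T(\operatorname{diag}(y_1,\dots,y_n)).$$

Let $M(s):I(s)\to I(-s)$ be the global intertwining operator, and put $\Psi(s)=\frac12\big(\Phi(s)-M(-s)\Phi(-s)\big)$. Its restriction to $\mathrm U(r,r)$ defines a genus $r$ Eisenstein series with parameter $s+\frac{n-r}2$. Write its Fourier coefficients as $e^{(r)}_T(y,s)q^T$.

**Theorem C.** *Assume (H). For $0\le r<n$ and nonsingular $T\in\operatorname{Herm}_r(F)$,*
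$$\widehat{\deg}\big(\widehat{\mathcal Z}(T,y)\,\widehat{\mathcal L}^{\,n-r}\big)=2c\,\frac d{ds}\Big|_{s=0}e^{(r)}_T(y,s).$$
*For $r=0$ the right side means $2c\frac{d}{ds}\Psi(s)(1)|_{s=0}$, and the left side is the arithmetic volume of $\mathcal M$.*

We do not treat the noncompact case $F_0=\mathbb Q$, where boundary terms arise.

### 1.5. Method

We add level structure at auxiliary primes and work modulo their logarithms. The difference of the two sides of Theorem B then becomes a functional on Schwartz functions. We show that it is equivariant for $\mathrm{SL}_2^n$, after shifting the constant terms by an unknown constant (§6). By (NS) it is supported on singular tuples, so an uncertainty principle (§5) forces it to vanish. We then separate the individual coefficients (§7) and show, using one self-intersection, that the unknown constant is zero (§8).

Several devices come from earlier work.

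* Degenerate Schwartz functions at two places appear in [YZZ], and a different uncertainty principle drives [LZ].
* Working modulo logarithms appears in [Zh] and [Ch].
* Modularity of arithmetic divisors up to constants, as in Proposition 6.1, is in the spirit of [MZ] and [Qi].
* The use of adjunction in §8 is inspired by [YZ].

## 2. The integral model

Let $\mathcal H_0,\mathcal H$ be the first de Rham homologies of $A_0,A$, with Hodge filtrations $\mathrm{Fil}_0,\mathrm{Fil}$. The two homologies are locally free over $O_F\otimes\mathcal O_{\mathcal M}$. Let $C$ be the CM type and $\iota_0\in C$ its distinguished element.

We normalize signatures as follows. On the generic fibre, $\mathrm{Fil}_0$ has rank one at the embeddings in $C$ and rank zero at the others. The bundle $\operatorname{Lie}A$ has rank one at $\iota_0$ and rank zero at the rest of $C$. Then $\mathcal L_E$ is the image of
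$$\operatorname{Hom}_{O_F}(\mathcal H_0,\mathcal H)\longrightarrow\operatorname{Hom}(\mathrm{Fil}_0,\operatorname{Lie}A).\tag{2.1}$$

**Lemma 2.1.** *The line $\mathcal L_E$ extends to a line subbundle $\mathcal L$ of the target of (2.1). For $x\ne0$, the locus $\mathcal Z(x)$ where $x$ deforms is étale locally a Cartier divisor. Its normal bundle is canonically $\mathcal L|_{\mathcal Z(x)}$. Over $\mathbb C$ this isomorphism is the derivative of $s_x$.*

*Proof.* The first claim can be checked after base change to a large complete discrete valuation ring $O$ over $O_E$. Only the local factor of $O_F\otimes O$ containing $\iota_0$ matters, and we pass to it. It has the form $O[X]/(Q)$ with $Q$ monic. Let $v$ be the corresponding place of $F_0$.

Suppose $v$ is unramified in $F$. Then $\bar\iota_0$ belongs to another factor. Let $Q_1=\prod(X-\iota(X))$, the product being over the $\iota\notin C$ belonging to our factor. The modules $Q_1\mathcal H_0$ and $Q_1\mathcal H$ are subbundles. On the generic fibre $\mathrm{Fil}_0=Q_1\mathcal H_0$, and $\mathrm{Fil}\subset Q_1\mathcal H$ with corank one. By flatness the same holds integrally. Hence
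$$\mathcal L=\operatorname{Hom}\big(\mathrm{Fil}_0/(X-\iota_0(X)),\ Q_1\mathcal H/\mathrm{Fil}\big)$$
is the required subbundle.

Suppose $v$ is ramified in $F$. It is then unramified over $\mathbb Q$, so the factor involves only $\iota_0,\bar\iota_0$, and $\mathrm{Fil}_0$ is a line bundle. The Krämer filtration gives a line subbundle $\mathcal L'\subset\operatorname{Lie}A$ on which $O_F$ acts through $\iota_0$ [Ho, §3]. Take $\mathcal L=\operatorname{Hom}(\mathrm{Fil}_0,\mathcal L')$.

By flatness, (2.1) takes values in $\mathcal L$. Let $\mathcal I$ be the ideal of $\mathcal Z(x)$. Modulo $\mathcal I^2$, the homomorphism $x$ induces an $O_F$-linear map $\mathcal H_0\to\mathcal H$. By Grothendieck–Messing theory, $\mathcal Z(x)$ is the zero locus of its image under (2.1). This gives a surjection $\mathcal L^{-1}|_{\mathcal Z(x)}\to\mathcal I/\mathcal I^2$, so $\mathcal I$ is locally principal.

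The ideal is nonzero on each component, by flatness and complex uniformization. So $\mathcal Z(x)$ is Cartier and the surjection is an isomorphism. Over $\mathbb C$, the map $\mathcal H_0\to\mathcal H$ is the flat extension of $x$, whose image under (2.1) is $s_x$. ∎

We also need the known shape of the special fibres. The model is smooth away from $\Sigma$. Above $\Sigma$:

> **(Fib)** A geometric fibre is a reduced normal crossings divisor $Y+\sum_sP_s$. Here $Y$ is smooth. The $P_s$ are disjoint copies of $\mathbb P^{n-1}$, up to automorphisms, and lie in the basic locus. Each meets $Y$ in a hypersurface.

At ramified places the $P_s$ are the exceptional divisors ([Kr], [HSY, §§2–3]). At almost self-dual places they form the balloon stratum, and $Y$ is the ground stratum ([LTXZZ, §5], [ZZ]).

## 3. Auxiliary level structure

Let $S$ be a finite set of odd primes, unramified in $F$ and not below $\Sigma$. Call $S$ *admissible* if $O_F[1/S]$ is a principal ideal domain and two distinct places $v_1,v_2$ of $F_0$ above $S$ are inert in $F$. By Chebotarev's theorem there are two disjoint admissible sets. Fix an admissible $S$ until §9, and put
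$$L=L_S=\sum_{p\in S}\overline{\mathbb Q}\log p\subset\mathbb C .$$
We write $\equiv$ for congruence modulo $L$. Since $L$ is countable, a continuous function of $y$ with values in $L$ is constant.

Let $\mathcal S$ be the space of $\overline{\mathbb Q}$-valued Schwartz functions on $V_S=\prod_{p\in S}V\otimes\mathbb Q_p$. Let $\varphi^\circ$ denote the characteristic function of $\Lambda_S$, or of a power of it. For $\varphi\in\mathcal S^{\otimes r}$, $b\in\mathrm{GL}_r(O_F[1/S])$, and a locally constant $f:\operatorname{Herm}_r(F_S)\to\overline{\mathbb Q}$, put
$$\varphi^b(x)=\varphi(xb^{-1}),\qquad (f\varphi)(x)=f(T(x))\varphi(x).$$

For small open $K\subset\mathrm U(\Lambda_S)$, add a $K$-level structure and a fixed rigidifying level structure on $A_0$ at $S$. This gives a regular projective scheme $X_K$ over $O_E[1/S]$, finite étale over $\mathcal M[1/S]$. The group $\mathrm U(V_S)$ acts on this tower by quasi-isogenies, preserving $\widehat{\mathcal L}$.

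For $K$-invariant $\varphi\in\mathcal S^{\otimes r}$ and nonsingular $T$, define $\widehat{\mathcal Z}(T,y,\varphi)$ as in §1.3, using $x\in\operatorname{Hom}(A_0,A)[1/S]^r$ with weight $\varphi(x)$. Put $\widehat{\mathcal Z}(0,y,\varphi)=\varphi(0)\widehat{\mathcal Z}(0,y)$.

We allow $\overline{\mathbb Q}$-coefficients and complex-valued Green functions. Intersection numbers on $X_K$ are then well defined in $\mathbb C/L$. Let $\langle\cdots\rangle$ be the intersection number divided by the degree of $X_K\to\mathcal M[1/S]$. It is independent of $K$ and invariant under $\mathrm U(V_S)$. When the Green functions depend smoothly on $y$, it lifts to a smooth function of $y$, unique up to a constant in $L$. If $T$ is not totally positive, pairings with $\widehat{\mathcal Z}(T,y,\varphi)$ are integrals, and we regard them as complex numbers.

Suppose that $\varphi\in\mathcal S^{\otimes r}$ is supported on tuples that are linearly independent at $v_1$, or on tuples that are linearly independent at $v_2$. It is a sum of pure tensors $\bigotimes\varphi_i$ with the same property. For these, the special divisors meet properly on the generic fibre. The star product formula [GS, Theorem 1.1] gives
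$$\Big\langle\prod_{i=1}^r\widehat{\mathcal Z}(t_i,y_i,\varphi_i)\cdot\beta\Big\rangle\equiv\sum_{\det T\ne0,\ T_{ii}=t_i}\big\langle\widehat{\mathcal Z}(T,\operatorname{diag}(y_i),\otimes\varphi_i)\cdot\beta\big\rangle\tag{3.1}$$
for any product $\beta$ of $n-r$ arithmetic divisors. The sum converges absolutely.

For a given $\varphi$, the matrices $T$ that contribute, here or to an Eisenstein series, lie in a lattice. Only finitely many of those with a given diagonal are totally positive semidefinite.

**Lemma 3.1.** *Let each of $D_1,\dots,D_{n-1}$ be a special divisor $\mathcal Z(t,\varphi)$ or $\mathcal L$. The ratio $\deg(D_1\cdots D_{n-1})/\deg(\mathcal L^{n-1})$ is the same on every connected component of $X_K(\mathbb C)$.*

*Proof.* On one copy of the Shimura variety of $\mathrm U(V^u)$, the product is represented by
$$\sum_x\varphi(h^{-1}x)\,\omega(x_1)\cdots\omega(x_{n-1}).$$
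Here $x$ has prescribed norms, $x_i=0$ when $D_i=\mathcal L$, and $\varphi$ includes the lattice conditions outside $S$. By strong approximation, $\det h$ identifies the components with a finite abelian group.

Integrate this form against $\chi(\det h)$, for a nontrivial character $\chi$ of that group, and unfold. The orbit of $x$ contributes a multiple of $\int_{[\mathrm U(x^\perp)]}\chi\circ\det$. This vanishes, because $x^\perp$ is nonzero and nondegenerate, so that $\det$ is surjective on its unitary group.

The degree is therefore the same on all components over a given $\sigma$. The total degree is independent of $\sigma$. ∎

Choose a line $\ell_s$ in each of the finitely many components $P_s$ of the geometric bad fibres of $X_K$.

**Lemma 3.2.** *An arithmetic divisor that is trivial in $\operatorname{Pic}(X_{K,E})\otimes\overline{\mathbb Q}$ and has degree zero on every $\ell_s$ is equivalent to $(0,f)$ for a smooth function $f$.*

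*Proof.* We may assume the divisor is vertical. Since $n\ge3$, each $P_s\cap Y$ is connected. So each connected component of a geometric fibre contains exactly one component of $Y$. Also $P_s\cdot\ell_s=-Y\cdot\ell_s\ne0$.

Degree zero on $\ell_s$ thus forces $P_s$ and the adjacent component of $Y$ to have the same multiplicity. Hence the divisor is a combination of connected components of fibres. These are pulled back from $\operatorname{Spec}\Gamma(X_K,\mathcal O)$, whose class group is finite. ∎

## 4. The Eisenstein series

For $\varphi\in\mathcal S^{\otimes n}$, define $\partial\mathrm{Eis}(\cdot,\varphi)$ and $e_T(y,\varphi)$ by replacing $\varphi^\circ$ with $\varphi$. They depend on $\varphi$ only through its $\mathrm U(V_S)$-coinvariants. Let $\rho$ be the Weil representation. We use two standard facts.

* At a finite place, $I_v(0)=\bigoplus_W\mathcal R(W)$, where $W$ runs over the hermitian spaces of dimension $n$. The summand $\mathcal R(W)$ is the space of $\mathrm U(W)$-coinvariants of the Schwartz space of $W^n$, and it is irreducible [KS]. This holds for all $n\ge1$.
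* The Eisenstein series is holomorphic at $s=0$. Its value there is zero for incoherent data. For a totally definite global space, it is twice the average of the theta series ([Ic], [Li, §2]).

**Lemma 4.1.** *Let $v\mid p\in S$ and $g\in G(F_{0,v})$. Then $\partial\mathrm{Eis}(\,\cdot\,g,\varphi)-\partial\mathrm{Eis}(\,\cdot\,,\rho(g)\varphi)$ is $\log p$ times a finite sum of holomorphic theta series with algebraic coefficients. Consequently*
$$e_T(y,f\varphi)\equiv f(T)\,e_T(y,\varphi),\tag{4.1}$$
$$e_{b^*Tb}(y,\varphi^b)\equiv e_T(byb^*,\varphi).\tag{4.2}$$
*Both congruences are equalities unless $T$ is totally positive semidefinite.*

*Proof.* The coherent terms are exactly equivariant. For the incoherent term, the translate by $g$ of the standard section of $\varphi$ is the standard section of $\rho(g)\varphi$ multiplied by $p^{s\kappa}$. Here $\kappa$ is a rational-valued locally constant function on $P\backslash G(F_{0,v})$.

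The difference of the two derivatives is therefore $\log p$ times the central value of an Eisenstein series whose section takes algebraic values at $v$. Decompose that section according to $\bigoplus_W \mathcal R(W)$, which is defined over $\overline{\mathbb Q}$. The incoherent part contributes zero. The other part, if present, belongs to a totally definite global space. This proves the first claim.

Taking $g\in N(F_{0,S})$ gives (4.1) for additive characters $f$. On a compact open subgroup containing $T$ and $T(\operatorname{supp}\varphi)$, every $f$ is a combination of characters. For (4.2), use invariance under the rational element $m(b)\in M(F_0)$. At finite places outside $S$, it acts on the section through the splitting character alone. ∎

**Lemma 4.2.** *If $T$ fails to be positive semidefinite at two real places $u,u'$, then $e_T(y,\varphi)=0$.*

*Proof.* Suppose a $T$-th Fourier coefficient of an automorphic form is holomorphic at $u$. It is then a multiple of $e^{2\pi i\operatorname{tr}(T_u\tau_u)}$, and it vanishes by moderate growth. The same holds at $u'$. This disposes of the coherent terms.

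A lowering operator at $u$ kills the incoherent section at $s=0$. It therefore takes the central derivative to the central value of an Eisenstein series that is still holomorphic at $u'$. The $T$-th coefficient of that series vanishes. So the $T$-th coefficient of the derivative is holomorphic at $u$, and it vanishes too. ∎

**Lemma 4.3.** *Let $T=T'\oplus0$, with $T'$ nonsingular of size $r$, and put $m=n-r$.*

1. *We have $e_T(wyw^*,\varphi)=e_T(y,\varphi)$ for all $w=\begin{pmatrix}1_r&0\\ *&1_m\end{pmatrix}\in\mathrm{GL}_n(F_\infty)$.*
2. *For $y=y'\oplus\lambda1_m$ with $\lambda\in\mathbb R_{>0}$, the coefficient of $q^T$ in $\mathrm{Eis}(\tau,s,\Phi)$ has the form*
$$\sum_{j=0}^m\lambda^{d((m-2j)s-j(m-j))}B_j(s,\Phi).$$
*The $B_j$ are meromorphic and independent of $\lambda$. The term $B_0$ is the coefficient of $q^{T'}$ in the Eisenstein series of $\Phi|_{\mathrm U(r,r)}$.*

*Proof.* Unfold for $\operatorname{Re}s\gg0$. The $N(F_0)$-orbits on the Lagrangian Grassmannian are represented by $U\oplus U^\perp$, for subspaces $U\subset F^n$. The character defined by $T$ is trivial on the stabilizer $N_U$ exactly when $U\subset\ker T$. So the coefficient is a sum, over these $U$, of integrals over $N_U(\mathbb A)\backslash N(\mathbb A)$.

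The Levi elements given by $w$ and by $1_r\oplus\sqrt\lambda\,1_m$ preserve these Lagrangians and the character. The first is unipotent, so it leaves each integral unchanged.

If $\dim U=m-j$, the second multiplies the section by $\lambda^{d(m-2j)(s+n/2)}$. It multiplies the measure on $N_U\backslash N\cong\operatorname{Herm}_{r+j}$ by $\lambda^{dj(r+j)}$. Dividing by the weight factor $\lambda^{dmn/2}$ gives the stated exponent. The term $U=\ker T$ is the genus $r$ Whittaker integral. The exponents are distinct for generic $s$, so each $B_j$ continues meromorphically. ∎

For nonsingular $T$ of size $n$, let $d_T(y,\varphi)\in\mathbb C$ be the lift of $\langle\widehat{\mathcal Z}(T,y,\varphi)\rangle$ given by the sum of the local contributions outside $S$.

**Lemma 4.4.** *The constant $c$ is algebraic. For nonsingular $T$ we have $d_T(y,\varphi)\equiv c\,e_T(y,\varphi)$, with equality unless $T$ is totally positive.*

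*Proof.* Let $v_1\mid p$, and consider the totally definite space that differs from $V$, among finite places, exactly at $v_1$. Choose a basis that lies in $\Lambda_v$ for $v\ne v_1$ and spans an almost self-dual lattice at $v_1$. Let $T$ be its Gram matrix.

The local densities away from $v_1$ are positive, and the normalized derived density at $v_1$ is $1$ [LZ]. Hence $e_T\ne0$. The proof of (4.1), with $f(T)=1$ and $f=0$ on $T(\Lambda_{v_1}^n)$, gives $e_T\in\overline{\mathbb Q}\log p$. The geometric side of (NS) lies in $\mathbb Q\log p$. So $c$ is algebraic.

Now let $T$ be any nonsingular matrix. If $V_S$ does not represent $T$, then $d_T=0$, and the claim follows from (4.1).

Otherwise $\mathrm{Diff}(T)$ has no place above $S$. By (4.2) with $b$ a scalar, which leaves $d_T$ unchanged, we may assume that $\Lambda_S$ represents $T$. One local Whittaker function outside $S$ vanishes at $s=0$. So $\varphi$ enters $e_T$ only through the *value* of its Whittaker function at $s=0$.

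Both sides are therefore $\mathrm U(V_S)$-invariant distributions supported on the single orbit $\{T(x)=T\}$. Such distributions are multiples of the invariant measure, which is nonzero on $\varphi^\circ$. They agree on $\varphi^\circ$ by (NS). ∎

## 5. An uncertainty principle

**Proposition 5.1.** *Let $V$ be an $n$-dimensional hermitian space for a quadratic extension of $p$-adic fields. Let $\mathcal D$ be a space of $\mathrm U(V)$-invariant distributions on $V^n$ that is stable under the Fourier transform in each of the $n$ variables. If every element of $\mathcal D$ is supported on $\{\det T(x)=0\}$, then $\mathcal D=0$.*

*Proof.* Suppose $\mathcal D\ne0$. Choose $\mu\in\mathcal D$ and $x\in\operatorname{supp}\mu$ with $r=\operatorname{rank}T(x)$ as large as possible. Then $m=n-r\ge1$.

A hermitian matrix of rank $r$ over a field has a nonzero principal minor of size $r$. So, after renumbering, $x_1,\dots,x_r$ span a nondegenerate subspace $W$. Let $B$ be the set of bases of $W$. By Witt's theorem, the map
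$$\mathrm U(V)\times B\times V^m\to V^n,\qquad(h,x',x'')\mapsto(hx',hx''),$$
is a principal $\mathrm U(W)\times\mathrm U(W^\perp)$-bundle over an open neighbourhood of $x$.

Pull $\mu$ back by integrating test functions along the fibres. By invariance, the result is $dh\otimes\mu'$, where $\mu'$ is a nonzero $\mathrm U(W^\perp)$-invariant distribution on $B\times W^m\times(W^\perp)^m$. This construction commutes with the Fourier transform in $x''$.

Let $x^\perp$ be the projection of $x''$ to $(W^\perp)^m$. Then
$$\operatorname{rank}T(x',x'')=r+\operatorname{rank}T(x^\perp).$$
By maximality of $r$, both $\mu'$ and its Fourier transform in $x''$ are supported on $T(x^\perp)=0$. Pair $\mu'$ with a suitable test function on $B\times W^m$. We obtain a nonzero $\mathrm U(W^\perp)$-invariant distribution $\mu''$ on $(W^\perp)^m$ such that $\mu''$ and its Fourier transform are both supported on $\{T=0\}$.

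In the Weil representation of $\mathrm U(m,m)$, the distribution $\mu''$ is therefore fixed by the Siegel unipotent subgroup and by its opposite. These generate the normal subgroup $\mathrm{SU}(m,m)$. Since $\dim W^\perp=m$, the coinvariant space $\mathcal R(W^\perp)$ is irreducible. So $\mathrm{SU}(m,m)$ acts trivially on it.

But the orbital integral over a basis of $W^\perp$ is a nonzero functional on $\mathcal R(W^\perp)$, and the Siegel unipotent subgroup acts on it by a nontrivial character. This is a contradiction. ∎

## 6. Products of $n$ special divisors

Consider smooth functions of $(\tau_1,\dots,\tau_m)\in(\mathbb H^d)^m$ that are modular of parallel weight $n$ in each variable, for some congruence subgroup of $\mathrm{SL}_2(F_0)$. The group $\mathrm{SL}_2(\mathbb A_{F_0,f})^m$ acts on them.

Holomorphic forms have a basis with algebraic Fourier coefficients, and algebraicity is preserved by this action [Sh, §1]. So the holomorphic forms with all coefficients in $L$ form a stable subspace. Let $\mathcal A_m$ be the quotient. An element of $\mathcal A_m$ is determined by its expansion $\sum_tc_t(y)q^t$, with the values $c_t(y)$ read modulo $L$.

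Put $G_i=\mathrm{SL}_2(F_{0,v_i})$. Consider a formal series of this kind that depends linearly on $\varphi\in\mathcal S^{\otimes m}$. We call it *equivariant* if it defines a map $\mathcal S^{\otimes m}\to\mathcal A_m$ commuting with $(G_1\times G_2)^m$. By Lemma 4.1, the restriction $\mathcal E(\varphi)$ of $\partial\mathrm{Eis}(\tau,\varphi)$ to diagonal $\tau$ is equivariant.

Define
$$\Theta(\tau,\varphi)=\sum_{t\in F_0}\widehat{\mathcal Z}(t,y,\varphi)q^t,\qquad I(\varphi_1\otimes\dots\otimes\varphi_n)=\Big\langle\prod_i\Theta(\tau_i,\varphi_i)\Big\rangle,\qquad H(\tau,\varphi)=\big\langle\Theta(\tau,\varphi)\,\widehat{\mathcal L}^{\,n-1}\big\rangle .$$
Let $\mathbf 1=(0,\text{constant})$ be normalized so that its integral pairing with $\widehat{\mathcal L}^{\,n-1}$ is $1$. Its pairing with $\prod_{j\ne i}\Theta(\tau_j,\varphi_j)$ is
$$\Gamma_i=\deg\Big(\prod_{j\ne i}\Theta(\tau_j,\varphi_j)_E\Big)\Big/\deg(\mathcal L_E^{n-1}),$$
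with both degrees taken on $X_{K,E}$.

By [Li, Theorem 3.5], the generic fibre of $\Theta$ is a holomorphic modular form valued in $\operatorname{Pic}(X_{K,E})_{\mathbb C}$, compatibly with the Weil representation. Thus $\Gamma_i$ is holomorphic, has algebraic coefficients, and is equivariant.

**Proposition 6.1.** *The series $J=I-\sum_iH(\tau_i,\varphi_i)\,\Gamma_i$ is equivariant.*

*Proof.* Fix $K$. The $K$-invariant Schwartz functions are stable under the Weil representation.

*Degrees on vertical lines.* Let $\ell=\ell_s$. By basic uniformization, $A_0$ is constant along $\ell$ and $A$ is isogenous to a constant abelian variety. The space $V_\ell=\operatorname{Hom}(A_0,A|_\ell)\otimes\mathbb Q$ is totally definite of dimension $n$.

For $0\ne x\in V_\ell$, let $\mu(x)$ be the degree of $\mathcal Z(x)$ on $\ell$, and put $\mu(0)=\deg\mathcal L|_\ell$. If $x$ lies in the lattice $\Lambda_\ell=\operatorname{Hom}(A_0,A|_\ell)[1/S]$, then $\mu(x)=\mu(0)$ by Lemma 2.1. Otherwise $\mu(x)$ is the length of $\mathcal Z(x)\cap\ell$, which depends only on $x+\Lambda_\ell$.

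The isogeny has bounded denominators, so $\mu$ is supported on finitely many cosets. Hence
$$\Theta\cdot\ell=\sum_{x\in V_\ell}\mu(x)\varphi(x)q^{(x,x)}$$
is a theta series, and it is equivariant.

*A modular lift.* Map an arithmetic divisor to its generic class and its degrees on the $\ell_s$. The image of this map is finite-dimensional. Choose arithmetic divisors $D_j$ that map to a basis of it. The image of $\Theta$ equals that of $\sum_jf_j(\tau,\varphi)D_j$, where the $f_j$ are equivariant holomorphic forms with algebraic coefficients.

By Lemma 3.2, each coefficient of $\Theta-\sum f_jD_j$ has the form $(0,f)$. The curvature of $\Theta$ is the Kudla–Millson theta series $\theta_{\rm KM}(\tau,\varphi)$. Let $g(\tau,\varphi)$ be the unique solution of
$$dd^cg=\theta_{\rm KM}-\sum_jf_j\,c_1(D_j)$$
with mean zero on each component of $X_K(\mathbb C)$. It is obtained by applying a fixed Green operator. So it is smooth, modular and equivariant.

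Put $\Theta'=\sum f_jD_j+(0,g)$. Then $\Theta=\Theta'+(0,\varepsilon)$, where the coefficients of $\varepsilon$ are locally constant on $X_K(\mathbb C)$.

*Conclusion.* The product of two locally constant classes is zero. Put $\bar\varepsilon=\langle(0,\varepsilon)\widehat{\mathcal L}^{\,n-1}\rangle$. By Lemma 3.1,
$$I=\Big\langle\prod_i\Theta'_i\Big\rangle+\sum_i\bar\varepsilon_i\Gamma_i,\qquad H=\langle\Theta'\widehat{\mathcal L}^{\,n-1}\rangle+\bar\varepsilon .$$
So $J=\langle\prod_i\Theta_i'\rangle-\sum_i\langle\Theta'_i\widehat{\mathcal L}^{\,n-1}\rangle\Gamma_i$. This is a finite sum of products of the $f_j$ with constants and with integrals of equivariant smooth forms. It is therefore equivariant. ∎

**Lemma 6.2.** *If $\varphi\in\mathcal S^{\otimes n}$ is supported on bases at $v_1$, or on bases at $v_2$, then $I(\varphi)=c\,\mathcal E(\varphi)$.*

*Proof.* Apply (3.1) with $r=n$, and Lemma 4.4. For singular $T$, (4.1) gives $e_T(y,\varphi)\equiv0$. For a fixed diagonal, all but finitely many of these congruences are equalities, so they may be summed. ∎

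Write $\mathcal S=\mathcal S_1\otimes\mathcal S_2\otimes\mathcal S_3$, with factors at $v_1$, at $v_2$, and at the remaining places. For $i=1,2$, let $\mathcal S_i^0$ be the hyperplane of functions vanishing at $0$. It is not stable under Fourier transform, so it generates $\mathcal S_i$ as a $G_i$-module.

**Proposition 6.3.** *There is a linear map $\alpha:\mathcal S\to\mathbb C/L$, of the form $\alpha(\zeta_1\otimes\zeta_2\otimes\zeta_3)=\zeta_1(0)\zeta_2(0)\alpha_3(\zeta_3)$, such that $H+\alpha$ is equivariant.*

*Proof.* Fix $\zeta_3$ and omit it from the notation. The construction below is linear in $\zeta_3$.

*Step 1.* We claim that for $\zeta_2\in\mathcal S_2^0$, the map $\zeta_1\mapsto H(\zeta_1\otimes\zeta_2)$ takes values in $\mathcal A_1$ and commutes with $G_1$.

We may assume $\zeta_2$ is supported near a vector $x\ne0$. By weak approximation, choose $x_2,\dots,x_n\in\Lambda$ that span a totally positive subspace and complete $x$ to a basis at $v_2$. Let $\varphi_j$ be the characteristic function of a small neighbourhood of $x_j$, and let $t_j=(x_j,x_j)$. With $\varphi_1=\zeta_1\otimes\zeta_2$, Lemma 6.2 gives, for every $\zeta_1$,
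$$H(\tau_1,\varphi_1)\,\Gamma_1=c\,\mathcal E-J-\sum_{i\ge2}H(\tau_i,\varphi_i)\,\Gamma_i .$$

Take the coefficient of $q_2^{t_2}\cdots q_n^{t_n}$ at $y_2=\dots=y_n=1$. The right side is modular in $\tau_1$ and $G_1$-equivariant in $\zeta_1$. The coefficient of $\Gamma_1$ is a nonzero rational number, because the divisors $\mathcal Z(t_j,\varphi_j)_E$ are effective, meet properly, and have a common point. This proves the claim. The same claim holds with the two places exchanged.

*Step 2.* Write any $\zeta_2$ as $\sum_jg_j\zeta_{2,j}$, with $g_j\in G_2$ and $\zeta_{2,j}\in\mathcal S_2^0$. Set
$$H'(\zeta_1\otimes\zeta_2)=\sum_jg_jH(\zeta_1\otimes\zeta_{2,j}).$$
To see that this is well defined, suppose $\sum g_j\zeta_{2,j}=0$. By Step 1, the right side is $G_1$-equivariant in $\zeta_1$ and vanishes on $\mathcal S_1^0$. So it vanishes identically.

The map $H'$ is equivariant and agrees with $H$ on $\mathcal S_1^0\otimes\mathcal S_2+\mathcal S_1\otimes\mathcal S_2^0$. Thus
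$$H'-H=\zeta_1(0)\zeta_2(0)\sum_ta_t(y)q^t$$
for some fixed series.

*Step 3.* Multiply $\zeta_1$ by $\psi_{v_1}(b(x,x))$, where $\psi$ is the standard additive character and $b\in F_{0,v_1}$. This multiplies the $t$-th coefficients of both $H$ and $H'$ by $\psi_{v_1}(bt)$, and it preserves $\zeta_1(0)$. Hence $a_t\equiv0$ for $t\ne0$.

The Maass lowering operator at a real place $u$ acts on coefficients as $y_u^2\,\partial/\partial y_u$. It kills the ambiguity by $L$. We have
$$y\,\partial_y\,\xi(\sqrt y\,x)=-e^{-4\pi yR(x)},\qquad y\,\partial_y(-\log y)=-1 .$$
So it sends $H$ to a multiple of the integral of the Siegel theta function of $V^u$, which is compatible with the Weil representation.

Therefore $\zeta_1\otimes\zeta_2\mapsto\zeta_1(0)\zeta_2(0)\,y_u^2\,\partial a_0/\partial y_u$ commutes with $G_1$. It vanishes on $\mathcal S_1^0\otimes\mathcal S_2$, hence everywhere. So $a_0$ is constant, and we take $\alpha_3(\zeta_3)=a_0$. ∎

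Put $\widehat{\mathcal Z}_\alpha(0,y,\varphi)=\widehat{\mathcal Z}(0,y,\varphi)+\alpha(\varphi)\mathbf 1$. Define $I_\alpha$ like $I$, using this constant term.

**Proposition 6.4.** *We have $I_\alpha(\varphi)=c\,\mathcal E(\varphi)$ for every $\varphi\in\mathcal S^{\otimes n}$.*

*Proof.* We have $I_\alpha=J+\sum_i(H+\alpha)(\tau_i,\varphi_i)\Gamma_i$, so $I_\alpha-c\,\mathcal E$ is equivariant. It is also $\mathrm U(V_{v_1})$-invariant. By Lemma 6.2 it kills the functions supported on bases at $v_1$, since $I_\alpha=I$ on them.

Fix the components of $\varphi$ away from $v_1$, and consider the kernel of $I_\alpha-c\,\mathcal E$ in $\mathcal S_1^{\otimes n}$. The complex distributions that annihilate this kernel satisfy the hypotheses of Proposition 5.1. So the kernel is the whole space. ∎

## 7. Individual Fourier coefficients

Let $T$ be nonsingular of size $r\le n$. Let $y$ have size $n$, with upper left $r\times r$ block $y'$. For $\varphi=\varphi'\otimes\varphi_{r+1}\otimes\dots\otimes\varphi_n$, put
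$$d_T(y,\varphi)=\Big\langle\widehat{\mathcal Z}(T,y',\varphi')\prod_{i>r}\widehat{\mathcal Z}_\alpha(0,y_i,\varphi_i)\Big\rangle,\qquad \prod_{i>r}y_i=\frac{\det y}{\det y'},$$
and extend linearly.

The part depending on $y$ has two terms. One is the integral of $g(T,y',\varphi(\cdot,0))\wedge c_1(\widehat{\mathcal L})^{n-r}$. The other is $\log N(\det y/\det y')$ times the degree of $\mathcal Z(T,\varphi(\cdot,0))_E$. Both occur with fixed constant factors. In particular, only the product of the $y_i$ matters.

Choose continuous lifts and put
$$D_T(y,\varphi)=d_T(y,\varphi)-c\,e_{T\oplus0}(y,\varphi).$$

**Proposition 7.1.** *We have $D_T(y,\varphi)\equiv0$, with equality if $T$ is not totally positive.*

*Proof.* *Step 1: a summed identity.* Let $f$ be the characteristic function of a compact open neighbourhood of $T$ in $\operatorname{Herm}_r(F_S)$ consisting of invertible matrices. Apply it to the first $r$ variables. In Proposition 6.4 for $f\varphi$, take the coefficient with index $(T_{11},\dots,T_{rr},0,\dots,0)$.

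A hermitian matrix with a zero diagonal entry in a nonzero row is indefinite at every real place. Since $d\ge2$, Lemma 4.2 leaves only matrices of the form $T^\sharp\oplus0$. Those with $T^\sharp$ singular contribute an element of $L$, by (4.1). With (3.1), we get
$$\sum_{T^\sharp}D_{T^\sharp}(y,f\varphi)\in L\qquad(y\text{ diagonal}),\tag{7.1}$$
where $T^\sharp$ runs over the nonsingular matrices with the same diagonal as $T$.

*Step 2: independence of $y$.* The sum (7.1) is continuous, hence constant. By (4.1), for diagonal $y$ and $\tilde y$,
$$\sum_{T^\sharp}f(T^\sharp)\big(D_{T^\sharp}(y,\varphi)-D_{T^\sharp}(\tilde y,\varphi)\big)=0 .$$
This is an absolutely convergent identity of complex numbers. Shrinking the support of $f$ to $T$ shows that $D_T(\cdot,\varphi)$ is constant on diagonal matrices.

Let $b=b'\oplus b''\in(\mathrm{SL}_r\times\mathrm{SL}_{n-r})(O_F[1/S])$. Unitary invariance of (1.1) gives
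$$g(b'^*Tb',y',\varphi'^{b'})=g(T,b'y'b'^*,\varphi').$$
Together with (4.2), this shows that $D_T(byb^*,\varphi)-D_{b'^*Tb'}(y,\varphi^b)$ is independent of $y$. So $D_T(byb^*,\varphi)$ is constant as $y$ varies over diagonal matrices.

Since $O_F[1/S]$ is dense in $F_\infty$, the same holds by continuity for all $b\in(\mathrm{SL}_r\times\mathrm{SL}_{n-r})(F_\infty)$. Any two positive hermitian matrices can be diagonalized simultaneously. Hence $D_T(\cdot,\varphi)$ is constant on block diagonal matrices. By Lemma 4.3(1), it is constant everywhere.

*Step 3: the value.* Suppose $T$ is not positive at $u$. Choose $a\in\mathrm{GL}_r(F_\infty)$ with $(a^*Ta)_{11}<0$ at $u$. Let $y'_u=a\operatorname{diag}(\lambda,1,\dots,1)a^*$, keep the other components fixed, and let $\lambda\to\infty$.

Then $|q^T|$ grows exponentially, so $e_{T\oplus0}\to0$ by moderate growth. The form $g(T,y',\cdot)$ is supported on the components over $u$. There $R((xa)_1)\ge|(a^*Ta)_{11}|$, so the form tends to zero uniformly by (1.1). Thus $D_T=0$.

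Finally, suppose $T$ is totally positive. Choose $f$ to vanish at the finitely many other totally positive matrices that can contribute to (7.1). Their terms lie in $L$ by (4.1), and the terms that are not totally positive are zero. Hence $D_T(y,\varphi)\equiv D_T(y,f\varphi)\equiv0$. ∎

## 8. The constant term

**Proposition 8.1.** *We have $\alpha=0$.*

*Proof.* Let $\varphi_2\in\mathcal S$. Choose a totally positive $t$ and a characteristic function $\varphi_1$ with $\mathcal Z(t,\varphi_1)_E\ne\emptyset$. In the last $n-2$ variables use $\varphi^\circ$ and $y_i=1$, and omit them from the notation. Put
$$\beta=\widehat{\mathcal Z}_\alpha(0,1,\varphi^\circ)^{n-2},\qquad b=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad T_0=\begin{pmatrix}t&0\\0&0\end{pmatrix},\qquad T_1=b^*T_0b=\begin{pmatrix}t&t\\t&t\end{pmatrix}.$$

Let $\varphi=f\cdot(\varphi_1\otimes\varphi_2)^b$. Here $f$ is the characteristic function of a neighbourhood of $T_1$ that excludes the finitely many other contributing semidefinite matrices with diagonal $(t,t)$. When $(x,x)=t$, we have $\varphi(x,x)=\varphi_1(x)\varphi_2(0)$.

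Let $\eta(y)$ be the height of the cycle $\mathcal Z(t,\varphi_1)$ with respect to $\widehat{\mathcal Z}(0,y)\cdot\beta$. It is an affine function of $\log N(y)$. Let
$$\Xi(y_1,y_2)=\frac12\int_{X_K(\mathbb C)}\sum_{(x,x)=t}\varphi_1(x)\,\xi(\sqrt{y_1}\,x)\,\omega(\sqrt{y_2}\,x)\wedge c_1(\widehat{\mathcal L})^{n-2}.$$
We divide both by the degree of $X_K$, as in $\langle\cdots\rangle$. The function $\Xi$ is continuous up to $y_2=0$. We compute $c\,e_{T_1\oplus0}(y,\varphi)$, for $y=\operatorname{diag}(y_1,y_2)$, in two ways.

*First computation.* Take the coefficient $(t,t,0,\dots,0)$ in Proposition 6.4. Write $\varphi$ as a sum of pure tensors supported in $\operatorname{supp}\varphi$, and compute each product by restricting the second divisor to the first.

By the choice of $f$, the only branch $\mathcal Z(x_2)$ that meets $\mathcal Z(x_1)$ is $x_2=x_1$. Its restriction is the normal bundle. By Lemma 2.1 and the normalization of the metric in §1.2, this hermitian line bundle is $\widehat{\mathcal Z}(0,y_2)$. So the pairs with $x_1=x_2$ contribute $\varphi_2(0)(\eta(y_2)+\Xi(y_1,y_2))$.

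The other pairs contribute their star products. These sum to $\sum_Td_T(y,\varphi)$, over the nonsingular $2\times2$ matrices $T$ with diagonal $(t,t)$ that are not totally positive. By Proposition 7.1, they cancel the corresponding Eisenstein terms exactly. Lemma 4.2 and (4.1) remove all remaining Eisenstein terms except that of $T_1$. Therefore
$$c\,e_{T_1\oplus0}(y,\varphi)\equiv\varphi_2(0)\big(\eta(y_2)+\Xi(y_1,y_2)\big).\tag{8.1}$$

*Second computation.* By (4.1) and (4.2), the same quantity is congruent to $c\,e_{T_0\oplus0}(byb^*,\varphi_1\otimes\varphi_2)$. The matrix $byb^*$ has upper left entry $y_1+y_2$ and determinant $y_1y_2$. Proposition 7.1 with $r=1$ gives
$$c\,e_{T_1\oplus0}(y,\varphi)\equiv\varphi_2(0)\Big(\eta\Big(\frac{y_1y_2}{y_1+y_2}\Big)+\Xi(y_1+y_2,0)\Big)+\alpha(\varphi_2)\frac{\deg(\mathcal Z(t,\varphi_1)_E\cdot\mathcal L^{n-2})}{\deg(\mathcal L_E^{n-1})}.\tag{8.2}$$

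The difference of the right sides of (8.1) and (8.2) is continuous with values in $L$. So it is a constant in $L$. Let $y_2\to0$ at all real places. The differences of the $\eta$-terms and of the $\Xi$-terms tend to zero. Hence the last term of (8.2) lies in $L$. Its degree factor is a nonzero rational number, so $\alpha(\varphi_2)=0$ in $\mathbb C/L$. ∎

## 9. Proofs of the theorems

**Theorem B.** By Propositions 6.4 and 8.1 with $\varphi=\varphi^\circ$, the difference of the two sides lies in $L_S$ for every admissible $S$. By Baker's theorem [Ba], the logarithms of the primes are linearly independent over $\overline{\mathbb Q}$. So $L_S\cap L_{S'}=0$ for disjoint $S$ and $S'$, and the difference is zero.

**The identity in Theorem A.** Fix $T$, $y$ and $b$ as in (1.2), and an admissible $S$. Since $O_F[1/S]$ is principal, we can rescale the $b_i$ so that each $\mathfrak a_i$ is supported above $S$. This does not change (1.2).

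Now $b\in\mathrm{GL}_n(O_F[1/S])$ and $\log N\mathfrak a_i\in L_S$. The function $(\varphi^\circ)^b$ is the characteristic function of $\prod_i\mathfrak a_i^{-1}\Lambda_S$. By Propositions 8.1 and 7.1, and by (4.2),
$$\widehat{\deg}(T,y)\equiv d_{T'}\big(y^\flat,(\varphi^\circ)^b\big)\equiv c\,e_{T'\oplus0}\big(y^\flat,(\varphi^\circ)^b\big)\equiv c\,e_T(y).$$
The outer terms do not depend on $S$, so they are equal, as before.

**Theorem C and the value of $c$.** Apply Lemma 4.3(2) to $T\oplus0$ and $y\oplus\lambda1_m$, where $m=n-r\geq1$. Write $B_j(s)=B_j(s,\Phi(s))$.

Each Laurent coefficient at $s=0$ of the $j$-th term is $\lambda^{-dj(m-j)}$ times a polynomial in $\log\lambda$. By linear independence, the terms $j=0,m$ can be separated from the others. The Eisenstein series vanishes at $s=0$, so
$$\lambda^{dms}B_0(s)+\lambda^{-dms}B_m(s)$$
vanishes at $s=0$ for all $\lambda$. It follows that $B_0$ and $B_m$ are holomorphic there, with $B_m(0)=-B_0(0)$.

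By the identity just proved, $e_{T\oplus0}(y\oplus\lambda1_m)$ is affine in $\log\lambda$. So the middle terms contribute nothing to it, and
$$e_{T\oplus0}(y\oplus\lambda1_m)=2dm\,B_0(0)\log\lambda+B_0'(0)+B_m'(0).\tag{9.1}$$

Comparing exponents of $\lambda$ in the functional equation $\mathrm{Eis}(s,\Phi)=\mathrm{Eis}(-s,M(s)\Phi)$ gives $B_m(s)=B_0(-s,M(s)\Phi(s))$. Hence
$$e_T^{(r)}(y,s)=\tfrac12\big(B_0(s)-B_m(-s)\big).$$
Setting $\lambda=1$ in (9.1) proves Theorem C.

Finally take $r=0$, so that $B_0(0)=1$. Comparing the coefficients of $\log\lambda$ in (9.1) and (1.2) gives
$$2dn\,c=-dn\,[E:F]\deg(\mathcal L_E^{n-1}).$$
This completes the proof of Theorem A. ∎
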